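\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{classificationtheorem*}{Classification Theorem}
\newtheorem*{technicallemma1*}{Technical Lemma 1}
\newtheorem*{technicallemma2*}{Technical Lemma 2}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
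\DeclareMathOperator{\mult}{mult}

\title{K-moduli of del Pezzo varieties of degree $2$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{We work over $\C$.}

\begin{document}

\begin{abstract}
A del Pezzo manifold of degree $2$ is a double cover of $\P^n$ branched along a quartic. The K-moduli space of these varieties has been described for $n=2$ and $n=3$. We describe it for every $n\geqslant4$. Each K-polystable limit is a double cover of $\P^n$ or of a cone over a quadric. The moduli space is the Proj of the ring of invariants of quartics that vanish to a prescribed order at the double quadrics.
\end{abstract}

\maketitle

\section{Introduction}

K-polystable Fano varieties of given dimension and volume form a projective moduli space. Its construction does not say which varieties occur in it, so this must be worked out for each deformation family. One hopes for an answer in terms of invariant theory. For instance, Malbon \cite{Malbon} proved that a smooth Fano threefold in family 2.21 is K-polystable exactly when the quadric used to construct it is GIT-polystable. Describing the whole moduli space is harder, since all singular limits have to be found as well. Few such descriptions are known in arbitrary dimension; see \cite{Problems}.

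After projective spaces and quadrics, the first Fano manifolds to consider are the del Pezzo manifolds, for which $-K_X\sim(n-1)L$ with $n=\dim X$. They have moduli when the degree $L^n$ is at most $4$. Their K-moduli spaces were found for $n=2$ by Mabuchi and Mukai \cite{MM} and by Odaka, Spotti and Sun \cite{OSS}. Spotti and Sun \cite{SS} treated degree $4$ in all dimensions. Degree $3$ was treated in \cite{LiuXu,Liu} for $n=3,4$, and for all $n$ in recent manuscripts of Kong--Shen--Zhao--Zhao and Pan--Wu, as reported in \cite{KLHX}. In degrees $3$ and $4$ the answer is the classical GIT quotient.

In degree $2$ this cannot be so. A double smooth quadric is a GIT-polystable quartic, but the double cover branched along it is reducible. What replaces it was determined in \cite{OSS} for $n=2$, and by Ascher, DeVleming and Liu \cite{ADL} for $n=3$. This paper treats all the remaining dimensions.

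Fix $n\geqslant4$. Let $V$ be the space of linear forms in $x_0,\ldots,x_n$, and put $S_k=\mathrm{Sym}^kV$. For $f,g\in S_4$ and $q\in S_2$, set
$$
X_f=\{z^2=f\}\subset\P(1^{n+1},2),\qquad
X_{q,g}=\{q=0,\ uv=g\}\subset\P(1^{n+1},2,2).
$$
Consider the stack of K-semistable $\Q$-Fano varieties of dimension $n$ and volume $2(n-1)^n$. Let $\M_n$ be the closure in it of the locus of smooth varieties $X_f$, and let $M_n$ be the good moduli space of $\M_n$.

\begin{classificationtheorem*}
Every K-polystable variety in $\M_n$ is isomorphic to some $X_f$ or to some $X_{q,g}$.
\end{classificationtheorem*}

By an \emph{invariant} we mean a homogeneous $\mathrm{SL}(V)$-invariant polynomial $F$ on $S_4$. Write $\mult F$ for its order of vanishing at $q^2$, where $q$ is a non-degenerate quadratic form. Put
$$
\eps=\frac{n-1}{2(n+1)},\qquad
I_k=\big\{\text{invariants $F$ of degree $k$ with }\mult F\geqslant\eps k\big\}.
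$$

\begin{maintheorem*}
Let $n\geqslant4$.
\begin{enumerate}
\item The stack $\M_n$ is a smooth connected component of the K-moduli stack. All its members are complete intersections of type $(2,4)$ in $\P(1^{n+1},2,2)$.
\item There is an isomorphism $M_n\cong\Proj\bigoplus_{k\geqslant0}I_k$.
\item The variety $X_f$ is K-semistable if and only if $F(f)\neq0$ for some $F\in I_k$ with $k>0$.
\item The variety $X_f$ is K-polystable (respectively, K-stable) if and only if $f$ is GIT-polystable (respectively, GIT-stable) and $F(f)\neq0$ for some invariant $F$ with $\mult F>\eps\deg F$.
\item If $X_{q,g}$ is K-semistable, then $q$ has rank at least $\frac{n+3}{2}$.
\end{enumerate}
\end{maintheorem*}

\begin{remark}
Double quadrics are not the only GIT-polystable quartics that are lost. Take $f=q^2+x_0^4$ with $q=x_1^2+\cdots+x_n^2$. It is GIT-polystable by Luna's criterion, applied to $\mathrm{SO}_n$. If $F\in I_k$, invariance under the diagonal torus makes $F(q^2+tx_0^4)$ zero or a multiple of $t^{k/(n+1)}$. Since $\frac{1}{n+1}<\eps$, it is zero. Hence $X_f$ is K-unstable.
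\end{remark}

\begin{remark}
For $n=4,5$, the Appendix turns (3) into ordinary GIT-semistability of an explicit covariant of $f$. We do not obtain such a form for $n\geqslant6$. For the varieties $X_{q,g}$ we prove only necessary conditions for K-semistability, and we do not treat degree $1$.
\end{remark}

We follow the moduli continuity method of \cite{MM,OSS,SS}. On a K-polystable limit, we first show that the limit of the hyperplane system maps onto $\P^n$ or onto a quadric. This step adapts an argument of K.~Liu and H.~Xu for cubics \cite{KLHX}, which they describe as close to that of Kong--Shen--Zhao--Zhao. For cubics the quadric is then ruled out, but here it does occur. Our new observation is that the quotient of two volume forms then gives a vector field on the limit. By reductivity it generates a $\Gm$-action, and this action determines the equations.

The paper is organised as follows. Section~\ref{sec:tools} states the results that we quote, and Section~\ref{sec:properties} gives basic properties of our varieties and their limits. Section~\ref{sec:classification} proves the Classification Theorem. Section~\ref{sec:technical} proves the two lemmas below, the first of which also shows that $\M_n$ is non-empty.

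\begin{technicallemma1*}
The set $U=\{f\in S_4\mid X_f\text{ is K-semistable}\}$ has complement of codimension at least $2$ in $S_4$.
\end{technicallemma1*}

\begin{technicallemma2*}
Let $\M^\circ\subset\M_n$ be the open substack of the varieties $X_f$. For $k$ sufficiently divisible, there is a positive power $\lambda_k$ of the CM line bundle, with exponent proportional to $k$, whose sections over $\M^\circ$ are the invariants of degree $k$. If $\M^\circ\neq\M_n$, such a section extends to $\M_n$ exactly when it lies in $I_k$. It then vanishes on $\M_n\setminus\M^\circ$ exactly when $\mult F>\eps k$.
\end{technicallemma2*}

The Main Theorem is deduced in Section~\ref{sec:main}.

\section{K-moduli \& the tangent sheaf}
\label{sec:tools}

We use the K-moduli theorem in the following form.

\begin{theorem}[{\cite{ABHLX,AHLH,BLX,BX,LXZ,XZ}}]
\label{thm:moduli}
K-semistability is open in $\Q$-Gorenstein families. K-semistable $\Q$-Fano varieties of fixed dimension and volume form a stack of finite type with a projective good moduli space. The points of this space are the K-polystable varieties, and these have reductive automorphism groups. A power of the CM line bundle descends to an ample line bundle on this space. Moreover, a family of K-semistable log Fano pairs over a punctured curve can be filled in, after a finite base change, by a K-polystable pair.
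\end{theorem}

\begin{theorem}[{\cite{LiuZhu,Zhuang}}]
\label{thm:cover}
For a finite Galois crepant morphism of log Fano pairs, the source is K-semistable (respectively, K-polystable) if and only if the target is.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{DGP} and \cite[Theorem 1.6]{LXZ}}]
\label{thm:tangent}
The tangent sheaf of a K-polystable $\Q$-Fano variety $X$ is slope semistable with respect to $-K_X$.
\end{theorem}

Now let $X$ be K-polystable of dimension $n$, with $-K_X\sim(n-1)L$ for a Weil divisor $L$. Let $\pi\colon\widetilde X\to X$ be a resolution. For a divisor $D$ on $\widetilde X$, write $\deg D=D\cdot(\pi^*L)^{n-1}/L^n$. If $p\colon\widetilde X\to W'$ is a surjective morphism to a smooth projective variety of dimension $s$, then $p^*\Omega^1_{W'}$ gives a subsheaf of rank $s$ in $\Omega^{[1]}_X$. So Theorem~\ref{thm:tangent} gives
\begin{equation}
\label{eq:slope}
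\deg p^*K_{W'}\leqslant-\frac{s(n-1)}{n}.
\end{equation}
If $D\subset\widetilde X$ is a prime divisor that is not $\pi$-exceptional, the valuative criterion \cite{Fujita,Li} gives
\begin{equation}
\label{eq:S}
S(D):=\frac{1}{L^n}\int_0^\infty\vol(\pi^*L-tD)\,dt\leqslant\frac{1}{n-1}.
\end{equation}

\section{Properties of del Pezzo varieties of degree $2$}
\label{sec:properties}

The varieties $X_f$ and $X_{q,g}$ belong to one family. For $(a,b,q,g)$ in $\A=\C^2\times S_2\times S_4$, set
$$
X_{a,b,q,g}=\{au+bv=q,\ uv=g\}\subset\P(1^{n+1},2,2).
$$
This is a flat family of complete intersections over $\A'=\{g\neq0,\ (a,b,q)\neq0\}$. For $a=b=0$ the fibre is $X_{q,g}$. For $ab\neq0$, the substitution $z=au-bv$ identifies the fibre with $X_f$, where
$$
f=q^2-4ab\,g.
$$
Let $\A^K\subset\A'$ be the open set over which the fibres are K-semistable $\Q$-Fano varieties. The sheaves $\O(j)$ are flat with Cohen--Macaulay fibres, and the canonical sheaf is $\O(1-n)$. So the family defines a morphism $\Phi$ from $\A^K$ to the K-moduli stack.

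\begin{lemma}
\label{lem:versal}
The morphism $\Phi$ is smooth.
\end{lemma}

\begin{proof}
Let $X=\Proj R$ be a fibre, where $R$ is the complete intersection ring of dimension $n+1$. Let $X^\circ\subset X$ be the locus where $x\neq0$; its complement consists of at most two points. The ideal $(x_0,\ldots,x_n)\subset R$ has depth at least $n\geqslant4$. Therefore
$$
H^0(X^\circ,\O(j))=R_j,\qquad H^1(X^\circ,\O(j))=H^2(X^\circ,\O(j))=0\qquad\text{for all }j.
$$
Let $\Lambda'\to\Lambda$ be a small extension of Artin rings. Let $X_{\Lambda'}$ be a flat deformation of $X$ whose restriction over $\Lambda$ comes from a $\Lambda$-point of $\A^K$. By the vanishing of $H^2$, the line bundle $\O(1)$ lifts to $X^\circ_{\Lambda'}$. By the vanishing of $H^1$, its section ring $R'$ is a flat lift of the corresponding ring over $\Lambda$.

Hence the generators and the two equations lift. Completing the square in $u$ and $v$ puts the second equation in the form $uv=g$, without changing anything over $\Lambda$. Finally, $X_{\Lambda'}$ and $\Proj R'$ agree on $X^\circ$, and so everywhere because $X$ is $S_2$.
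\end{proof}

\begin{lemma}
\label{lem:open}
The preimage $\Phi^{-1}(\M^\circ)$ is $\A^K\cap\{ab\neq0\}$. Moreover $\M^\circ\cong[U/G]$, where $G=(\mathrm{GL}(V)\times\Gm)/\Gm$ acts by linear changes of $x$ and rescalings of $z$.
\end{lemma}

\begin{proof}
If $ab=0$, then $X_{a,b,q,g}$ contains a point with $x=0$. The reflexive sheaf $\O(1)$ is invertible on a punctured neighbourhood of this point, but not at the point. By Grothendieck's parafactoriality theorem \cite[XI.3.13]{SGA2}, this cannot happen on a local complete intersection of dimension at least $4$. As $X_f$ is a local complete intersection, the first claim follows.

The Picard group of a $\Q$-Fano variety is torsion free, so $\O(1)$ is the only line bundle on $X_f$ whose $(n-1)$-th power is anticanonical. Thus a family in $\M^\circ$ is canonically a double cover of a $\P^n$-bundle. \'Etale locally it is given by an equation $z^2=f$, and the choices of coordinates form a $G$-torsor.
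\end{proof}

\begin{lemma}
\label{lem:ring}
Let $X\in\M_n$ be K-polystable. Then $-K_X\sim(n-1)L$ for a Weil divisor $L$ such that
$$
R:=\bigoplus_{j\geqslant0}H^0(X,jL)=B[z]/(z^2-f_0).
$$
Here $B$ is a graded domain with Hilbert series $(1-t)^{-n-1}$, the element $z$ has degree $2$, and $f_0\in B_4$.
\end{lemma}

\begin{proof}
Choose a family of smooth K-semistable varieties $X_f$ over a punctured curve that tends to $[X]$ in $M_n$. Apply Theorems~\ref{thm:cover} and~\ref{thm:moduli} to the pairs $(\P^n,\frac12\{f=0\})$. After a base change, they extend to a family $(\mathcal Z,\frac12\mathcal D)$ over a discrete valuation ring, with K-polystable central fibre $(Z,\frac12D)$.

Since $Z$ is integral and principal, the class group of $\mathcal Z$ is generated by the closure $\mathcal L$ of a hyperplane. So $\mathcal D\sim4\mathcal L$ and $K_{\mathcal Z}\sim-(n+1)\mathcal L$, which shows that $\mathcal L$ is $\Q$-Cartier and ample. The sheaves $\O(j\mathcal L)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM}, so they restrict to $\O_Z(jL_Z)$, where $L_Z=\mathcal L|_Z$. Kawamata--Viehweg vanishing now gives $h^0(Z,jL_Z)=\dim S_j$ for $j\geqslant0$. Put $B=\bigoplus_jH^0(Z,jL_Z)$.

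Let $\mathcal X=\Spec(\O\oplus\O(-2\mathcal L))$ be the double cover branched along $\mathcal D$. It is crepant over $(\mathcal Z,\frac12\mathcal D)$ and \'etale over the generic point of $Z$. Its central fibre is therefore a $\Q$-Fano variety, which is K-polystable by Theorem~\ref{thm:cover}. As $M_n$ is separated, this fibre is $X$. Take $L$ to be the pullback of $L_Z$.
\end{proof}

\section{Proof of Classification Theorem}
\label{sec:classification}

Let $X$, $L$, $R$ and $B$ be as in Lemma~\ref{lem:ring}, and identify $R_1=B_1$ with $V$. Let $T\subset B$ be the subalgebra generated by $V$. Then $W=\Proj T\subset\P^n$ is integral and non-degenerate.

If $W=\P^n$, then $T$ and $B$ have the same Hilbert series. So $B=T$ and $X=X_{f_0}$. From now on we assume that $s=\dim W<n$. The next two lemmas follow the argument for cubics in \cite{KLHX}, applied here to the Stein factorisation.

\begin{lemma}
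\label{lem:minimal}
The variety $W$ has minimal degree, and $\C(W)$ is algebraically closed in $\C(X)$.
\end{lemma}

\begin{proof}
Let $W'\to W$ be a smooth projective model of the algebraic closure of $\C(W)$ in $\C(X)$. The pullback $H$ of the hyperplane class is big and free. Choose $\widetilde X$ with a morphism $p\colon\widetilde X\to W'$. Then $p^*H$ is the moving part of the pullback of $|L|$, so that
$$
\deg p^*H\leqslant1,\qquad h^0(W',H)\leqslant n+1.
$$
By \eqref{eq:slope}, we have $\deg p^*(K_{W'}+(s-1)H)\leqslant\frac sn-1<0$. Hence $h^0(K_{W'}+(s-1)H)=0$.

Cut by general members of $|H|$ to get smooth irreducible varieties $W'=W_s\supset\cdots\supset W_1$, with $\dim W_j=j$. Since $W'$ is rationally connected, $H^1(\O_{W'})=0$. By Kawamata--Viehweg vanishing, $H^1(\O_{W_j})=0$ for all $j\geqslant2$. For such $j$ we also have $H^1(K_{W_j}+(j-2)H)=0$, by the same theorem if $j\geqslant3$ and by Serre duality if $j=2$. So the restriction maps
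$$
H^0\big(K_{W_j}+(j-1)H\big)\to H^0\big(K_{W_{j-1}}+(j-2)H\big),\qquad H^0(W_j,H)\to H^0(W_{j-1},H)
$$
are surjective. The first ones give $W_1\cong\P^1$, and then the second ones give $h^0(W',H)=H^s+s$. Therefore
$$
[\C(W'):\C(W)]\cdot\deg W=H^s\leqslant n+1-s=\operatorname{codim}W+1\leqslant\deg W.
$$
Equality holds throughout, which proves both claims.
\end{proof}

\begin{lemma}
\label{lem:quadric}
The variety $W$ is a quadric hypersurface of rank at least $4$.
\end{lemma}

\begin{proof}
Suppose not. By the classification of varieties of minimal degree \cite{EH}, there are two cases. In both, $W$ is allowed to be a cone over the variety named.

\textbf{Case 1.} $W$ is the Veronese surface, or a rational normal scroll with a summand of degree at least $2$. This includes quadrics of rank $3$.

Then there are a non-zero $x\in V$ and a non-constant $\varphi\in\C(W)$ with $x\varphi^2\in V$. Let $D$ be a component of the polar divisor of $\varphi$ on $X$. The divisor of $x$ contains $2D$, so $\vol(\pi^*L-tD)\geqslant(1-\frac t2)^nL^n$ for $0\leqslant t\leqslant2$. Hence $S(D)\geqslant\frac{2}{n+1}$. This contradicts \eqref{eq:S}, because $n\geqslant4$.

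\textbf{Case 2.} $W$ is the Segre variety $\P^1\times\P^l$ with $l\geqslant2$.

Then $2(l+1)\leqslant n+1$, so $n\geqslant5$. Choose $\widetilde X$ with morphisms to $\P^1$ and $\P^l$, and let $H_1$ and $H_2$ be the pullbacks of the hyperplane classes. The class $\pi^*L-H_1-H_2$ is $\Q$-effective. Let $D$ be a component of a general fibre over $\P^1$. For $0\leqslant t\leqslant1$ we have
$$
\vol(\pi^*L-tD)\geqslant\big((1-t)\pi^*L+tH_2\big)^n\geqslant\big((1-t)^n+nt(1-t)^{n-1}\deg H_2\big)L^n.
$$
So $S(D)\geqslant\frac{1+\deg H_2}{n+1}$, and \eqref{eq:S} gives $\deg H_2\leqslant\frac{2}{n-1}$. On the other hand, \eqref{eq:slope} for the map to $\P^l$ gives
$$
\deg H_2\geqslant\frac{l(n-1)}{(l+1)n}\geqslant\frac{2(n-1)}{3n}.
$$
Thus $(n-1)^2\leqslant3n$, which is false for $n\geqslant5$.
\end{proof}

So $T=\C[x_0,\ldots,x_n]/(q)$, and the affine quadric $Q=\Spec T$ has terminal singularities. Since $\Frac T=\C(W)(x_0)$ and $\Frac R=\C(X)(x_0)$, Lemma~\ref{lem:minimal} shows that $\Frac T$ is algebraically closed in $\Frac R$.

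The cone $Y=\Spec R$ is normal of dimension $n+1$. As $-K_X\sim(n-1)L$, its canonical sheaf has a generator $\Omega$ that is homogeneous of degree $n-1$. The canonical sheaf of $Q$ is generated by the residue of $dx_0\wedge\cdots\wedge dx_n/q$, which also has degree $n-1$. Let $\eta$ be the pullback of this residue to $Y$.

Let $\Gamma\subset Y$ be a prime divisor with local equation $\gamma$. For a non-zero rational differential form $\sigma$ on $Y$, let $o_\Gamma(\sigma)$ be the largest integer $o$ for which $\gamma^{-o}\sigma$ is a section of $\Omega^\bullet_Y(\log\Gamma)$ at the generic point of $\Gamma$. For example, $o_\Gamma(\Omega)=1$.

The restriction of $\ord_\Gamma$ to $\Frac T$ is either trivial, or equal to $e\cdot\ord_E$ for an integer $e\geqslant1$ and a prime divisor $E$ over $Q$; see \cite[Lemma 4.1]{BHJ}. In the second case we say that $\Gamma$ \emph{lies over} $E$. Logarithmic forms pull back to logarithmic forms, so in this case
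\begin{equation}
\label{eq:order}
o_\Gamma(\eta)\geqslant e\,A_Q(E)\geqslant1,
\end{equation}
where $A_Q$ is the log discrepancy. In both cases, $\eta$ is regular at the generic point of $\Gamma$.

Therefore the equation $\iota_\theta\Omega=\eta$ defines a non-zero derivation $\theta$ of $R$. It has degree $0$, since $\Omega$ and $\eta$ have the same degree. It kills $T$, since $\theta(x_i)\Omega=dx_i\wedge\eta=0$.

\begin{lemma}
\label{lem:torus}
Let $N$ be the identity component of the group of graded automorphisms of $R$ that fix $T$ pointwise. Then $N\cong\Gm$, and $\theta$ spans its Lie algebra.
\end{lemma}

\begin{proof}
The group of graded automorphisms of $R$ is an extension by $\Gm$ of the stabiliser of the class of $L$ in $\Aut(X)$. This stabiliser contains $\Aut^0(X)$, because $\mathrm{Cl}(X)$ is finitely generated. So the group is reductive by Theorem~\ref{thm:moduli}. Its subgroup $N$ is normal, and is thus reductive too. The Lie algebra of $N$ consists of the derivations of degree $0$ that kill $T$, so it contains $\theta$.

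The group $N$ acts faithfully on $Y$ and preserves the fibres of $Y\to Q$, so its orbits have dimension at most $1$. Hence it has rank $1$. It is neither $\mathrm{SL}_2$ nor $\mathrm{PGL}_2$, because a one-dimensional orbit of these groups is a projective line, while $Y$ is affine.
\end{proof}

\begin{lemma}
\label{lem:closed}
A homogeneous element of $R$ that is algebraic over $T$ lies in $T$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:torus}, there is a non-zero $\tau\in R$ with $\theta(\tau)=c\tau$ for some $c\in\C^*$. Contracting both sides with $\theta$ shows that
$$
c\,\Omega=\frac{d\tau}{\tau}\wedge\eta.
$$
If $\Gamma$ lies over $E$, this identity and \eqref{eq:order} give $1=o_\Gamma(\Omega)\geqslant o_\Gamma(\eta)\geqslant A_Q(E)$. Since $Q$ is terminal, $E$ must be a prime divisor on $Q$ itself.

Now suppose that a homogeneous $y\in R\setminus T$ is algebraic over $T$. Then $y\in\Frac T$. As $T$ is normal, $y$ has a pole along the cone over some prime divisor $\Delta\subset W$. No divisor of $Y$ lies over this cone, because $y$ is regular on $Y$.

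The group $\Aut^0(W)$ acts transitively on the smooth locus of $W$ and trivially on $\mathrm{Cl}(W)$, so $\Delta$ moves in its linear system. Choose a non-constant $\varphi\in\C(W)$ with poles only along $\Delta$. By the previous two paragraphs, $\ord_\Gamma\varphi\geqslant0$ for every prime divisor $\Gamma\subset Y$. Thus $\varphi\in R_0=\C$, which is a contradiction.
\end{proof}

We can now finish the proof. Since $\dim B_2=\dim T_2+1$, there is an element $y\in B_2\setminus T_2$. It is transcendental over $T$ by Lemma~\ref{lem:closed}. So $T[y]$ has Hilbert series
$$
\frac{1-t^2}{(1-t)^{n+1}}\cdot\frac{1}{1-t^2},
$$
and hence $B=T[y]$. Write $f_0=c_0y^2+c_2y+c_4$ with $c_i\in T_i$. If $c_0=0$, then $2z\partial_y+c_2\partial_z$ is a non-zero locally nilpotent derivation of $R$ that has degree $0$ and kills $T$. This contradicts Lemma~\ref{lem:torus}. So $c_0\neq0$, and completing the square turns $z^2=f_0$ into $uv=g$. Thus $X\cong X_{q,g}$. \qed

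\begin{corollary}
\label{cor:component}
The stack $\M_n$ is the image of $\Phi$. It is a smooth connected component of the K-moduli stack.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:versal}, the image of $\Phi$ is a smooth open substack in which the smooth varieties $X_f$ are dense. Its closure is therefore $\M_n$. Every point of $\M_n$ specialises to a K-polystable one, and that lies in the image by the Classification Theorem. Since the image is open, it is all of $\M_n$.
\end{proof}

\section{Proof of the Technical lemmas}
\label{sec:technical}

\begin{proof}[Proof of Technical Lemma 1]
Fix $(a_i,b_i)\in(\C^*)^2$ for $1\leqslant i\leqslant n$, with distinct ratios $a_i/b_i$. We claim that
$$
f=\Big(\sum_{i=0}^na_ix_i^2\Big)\Big(\sum_{i=0}^nb_ix_i^2\Big)
$$
lies in $U$ for every $(a_0,b_0)\neq(0,0)$.

Put $y_i=x_i^2$. Let $\Gamma\subset\P^n$ be the sum of the $n+3$ hyperplanes given by the forms $y_0,\ldots,y_n$, $\sum a_iy_i$ and $\sum b_iy_i$. By Theorem~\ref{thm:cover}, applied twice, it is enough to show that $(\P^n,\frac12\Gamma)$ is K-semistable.

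The vectors $(a_i,b_i)$, $(1,0)$ and $(0,1)$ are non-zero, and no three of them are proportional. So every non-trivial linear relation among our $n+3$ forms involves at least $n+1$ of them, and any $n+2$ of them span. It follows that $\Gamma$ has simple normal crossings away from finitely many points, each lying on $n+1$ of the hyperplanes. Since $\frac{(n+1)^2}{n+3}\leqslant n$, the Calabi--Yau pair $(\P^n,\frac{n+1}{n+3}\Gamma)$ is log canonical. Interpolating between this pair and $\P^n$ in the valuative criterion proves the claim.

The complement of $U$ is closed and $\mathrm{GL}(V)$-invariant. A divisorial component of it would be the zero set of an invariant $F$ of some degree $k>0$. Every monomial of $F$ has total weight $\frac{4k}{n+1}$ in $x_0$. So $F(f)$ is zero or homogeneous of degree $\frac{2k}{n+1}>0$ in $(a_0,b_0)$. It therefore vanishes for some $(a_0,b_0)\neq(0,0)$, contradicting the claim.
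\end{proof}

For the second lemma we need the CM class of a family of weighted complete intersections. Let $h$ be the tautological class. Suppose that the coordinates are sections of $m_jh+w_j$ and the equations are sections of $d_ih+s_i$, where $w_j$ and $s_i$ are (possibly equivariant) divisor classes on the base. Suppose also that the fibres have dimension $n$, index $n-1$ and degree $2$. The relative anticanonical class is
$$
-K=(n-1)h+\sum w_j-\sum s_i.
$$
The relation $\prod(m_jh+w_j)=0$ shows that $h^{n+1}$ pushes forward from the family to $2\big(\sum s_i/d_i-\sum w_j/m_j\big)$. The CM class $\lambda$ is minus the pushforward of $(-K)^{n+1}$, so
\begin{equation}
\label{eq:CM}
\lambda=2\kappa\Bigg(\sum_i\Big(1-\frac{2\eps}{d_i}\Big)s_i-\sum_j\Big(1-\frac{2\eps}{m_j}\Big)w_j\Bigg),\qquad\kappa=(n+1)(n-1)^n.
\end{equation}

\begin{proof}[Proof of Technical Lemma 2]
Put $\lambda_k=\frac k\kappa\lambda$. We use the Deligne pairing to define it over the whole base of each family. In \eqref{eq:CM} we always take $w_j=0$ for the coordinates $x_j$. We write $[\,\cdot\,]$ for the class of which a coefficient is a section.

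First consider $z^2=f$ over $S_4\setminus\{0\}$. Here $s=[f]$ and $w_z=\frac12[f]$, so $\lambda_k=k[f]$. The bundle $\lambda_k$ is trivial on $S_4\setminus\{0\}$, uniquely up to a scalar. By Lemma~\ref{lem:open}, its sections over $\M^\circ$ are thus the $\mathrm{SL}(V)$-invariant functions on $U$ that are homogeneous of degree $k$. These are polynomials by Technical Lemma 1.

Next consider the family over $\A'$. The torus $\Gm^3$ acts on it by rescaling $u$, $v$ and the first equation. We have
$$
[q]=s_1,\qquad[a]=s_1-w_u,\qquad[b]=s_1-w_v,\qquad[g]=s_2=w_u+w_v.
$$
With $[f]=2s_1$, formula \eqref{eq:CM} becomes
$$
\lambda_k=k\big((2-2\eps)s_1+\eps s_2\big)=k[f]-\eps k\big([a]+[b]\big).
$$
The complement of $\A'$ in $\A$ has codimension at least $2$, so $\lambda_k$ is again trivial, uniquely up to a scalar. Where $ab\neq0$ and $f\neq0$, our two trivialisations differ by a unit. Such a unit is a constant times a Laurent monomial in $a$ and $b$, and its exponents are read off from the last formula. Hence the section defined by an invariant $F$ pulls back to a non-zero constant multiple of
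\begin{equation}
\label{eq:section}
\frac{F(q^2-4ab\,g)}{(ab)^{\eps k}}.
\end{equation}

The morphism $\Phi\colon\A^K\to\M_n$ is smooth and surjective. So the section extends to $\M_n$ if and only if \eqref{eq:section} is regular on $\A^K$. If $\M^\circ\neq\M_n$, then $\A^K$ meets $\{ab=0\}$, and by symmetry it meets both components. The order of \eqref{eq:section} along each of them is $\mult F-\eps k$. This proves the remaining claims.
\end{proof}

\section{Proof of Main Theorem}
\label{sec:main}

Part (1) is Corollary~\ref{cor:component}. For $k$ sufficiently divisible, put $J_k=H^0(\M_n,\lambda_k)$. By Technical Lemma 2, this is a space of invariants of degree $k$. By Theorem~\ref{thm:moduli}, we have $M_n\cong\Proj\bigoplus J_k$.

\textbf{Step 1.} \emph{A quartic $f$ lies in $U$ if and only if $F(f)\neq0$ for some $F\in J_k$ with $k>0$.}

If $f\in U$, such an $F$ exists because the CM line bundle is ample. Conversely, let $F\in J_k$ with $k>0$. The morphism $U\to\M^\circ$ is a $G$-torsor by Lemma~\ref{lem:open}, so it is affine. The inclusion $\M^\circ\to\M_n$ is affine too, since its pullback to $\A^K$ is the complement of $\{ab=0\}$. The morphism $\M_n\to M_n$ is cohomologically affine. So the composition $U\to M_n$ is an affine morphism of schemes \cite{Alper}.

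The locus in $M_n$ where $F\neq0$ is affine, and hence so is $U\cap\{F\neq0\}$. By Technical Lemma 1, its complement in the smooth affine variety $\{F\neq0\}\subset S_4$ has codimension at least $2$. This complement must therefore be empty.

\textbf{Step 2.} \emph{Proof of} (2) \emph{and} (3).

Suppose that $\M^\circ=\M_n$. Then $J_k$ contains all invariants of degree $k$, so Step 1 shows that $U$ contains every GIT-semistable quartic. But $q^2$ is GIT-semistable for $q$ non-degenerate, and $X_{q^2}$ is reducible. So $\M^\circ\neq\M_n$, and Technical Lemma 2 gives $J_k=I_k$. Passing to a Veronese subring changes neither the Proj nor the common zeros of the elements of positive degree. This proves (2) and (3).

\textbf{Step 3.} \emph{Proof of} (4).

If $X_f$ is K-polystable, it is a closed point of $\M_n$. Its image in $M_n$ is then disjoint from the image of the closed substack $\M_n\setminus\M^\circ$. So some $F\in J_k$ vanishes on that substack but not at $f$. By Technical Lemma 2, we have $\mult F>\eps k$.

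Conversely, let $F$ be any invariant with $\mult F>\eps\deg F$ and $F(f)\neq0$. Replacing it by a power, we may assume that it lies in some $J_k$. By Technical Lemma 2 and Step 1, the preimage in $\M_n$ of the locus $\{F\neq0\}\subset M_n$ is $[\{F\neq0\}/G]$. So $X_f$ is K-polystable if and only if the $G$-orbit of $f$ is closed in $\{F\neq0\}$, that is, if and only if $f$ is GIT-polystable. On both sides, stability means polystability with a finite stabiliser.

\textbf{Step 4.} \emph{Proof of} (5).

If $X_{q,g}$ is K-semistable, then \eqref{eq:section} is non-zero at $(0,0,q,g)$ for some $F\in J_k$ with $k>0$. In other words, the coefficient of $t^{\eps k}$ in $F(q^2+tg)$ is non-zero. This coefficient is an invariant polynomial in $(q,g)$ of degree $2(1-\eps)k$ in $q$. Each of its monomials has total weight $\frac{4k}{n+1}$ in each variable $x_i$.

Choose coordinates in which $q$ involves only $\rho=\operatorname{rank}q$ variables. The coefficients of $q$ contribute weight $4(1-\eps)k$ to these variables. So $4(1-\eps)k\leqslant\frac{4k\rho}{n+1}$, which gives $\rho\geqslant\frac{n+3}{2}$. \qed

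\section*{Appendix}

Here we make the criteria of the Main Theorem explicit in two cases. Let $C(f)$ be the covariant given by evaluating at $f$ all cubic forms on $S_4$ that vanish on squares.

\begin{corollary}
For $n=4$, the variety $X_f$ is K-semistable if and only if $f\otimes C(f)^{\otimes3}$ is GIT-semistable. For $n=5$, it is K-semistable if and only if $C(f)$ is GIT-semistable.
\end{corollary}

\begin{proof}
The squares form a smooth subvariety $\Sigma\cong\P(S_2)$ of $\P(S_4)$. For binary quartics this is the projected Veronese surface, which is classically cut out by the seven cubic coefficients of the sextic covariant. In general, we obtain cubics vanishing on $\Sigma$ by restricting to lines. A quartic is a square if it is a square on every line, and $q$ divides $g$ if it does so on a general line. So these cubics cut out $\Sigma$ both as a set and on tangent spaces, and hence as a scheme.

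Let $H$ and $E$ be the hyperplane class and the exceptional divisor on the blow-up of $\Sigma$. Then $C$ generates $3H-E$. For $\eps k$ an integer, $I_k$ is the space of invariant sections of $k(H-\eps E)$. For $n=4$ we have $10(H-\eps E)=H+3(3H-E)$, and for $n=5$ we have $3(H-\eps E)=3H-E$. In each case the stated covariant generates the line bundle, so the section ring is finite over the subring that it generates. The same then holds for their rings of invariants, and part (3) of the Main Theorem applies.
\end{proof}

The next statement can also be deduced from the K-stability of smooth quartics \cite{KLHX}.

\begin{corollary}
Every smooth $X_f$ with $n\geqslant4$ is K-stable.
\end{corollary}

\begin{proof}
The discriminant has degree $(n+1)3^n$. Take $q$ and $g$ general. The singular points of the quartics $q^2+tg$ with $t\neq0$ are the zeros of the logarithmic form $d\log(g/q^2)$ on $\P^n$. Counted with their Milnor numbers, they give the non-zero roots $t$ of the discriminant. Their number is the coefficient of $h^n$ in
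$$
\frac{(1-h)^{n+1}}{(1-2h)(1-4h)},
$$
which is $\frac12(3^{n+1}-1)$. So the discriminant vanishes at $q^2$ to order $(n+1)3^n-\frac12(3^{n+1}-1)$, and this is more than half of its degree. Since $\eps<\frac12$ and smooth quartics are GIT-stable, part (4) of the Main Theorem applies.
\end{proof}

\end{document}
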